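\documentclass[10pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Open Four-Manifolds with Nonnegative Ricci and Isotropic Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complete noncompact 4-manifold with nonnegative Ricci curvature and positive isotropic curvature is either covered by $\R\times S^3$ or is aspherical, with fundamental group a subgroup of $\Q$. This is a four-dimensional counterpart, up to homotopy, of the theorem of Schoen-Yau on open 3-manifolds. When both curvatures are only nonnegative and the volume grows faster than $r^3$, we prove that the manifold is diffeomorphic to $\R^4$. This extends the four-dimensional case of a theorem of He-Lee, and the exponent $3$ is optimal.
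\end{abstract}

\section{Introduction}

A basic question about open manifolds is which curvature conditions force them to be Euclidean spaces. In dimension 2, Cohn-Vossen showed that a complete noncompact surface of positive curvature is a plane. Gromoll and Meyer \cite{GM} extended this to positive sectional curvature in higher dimensions. In dimension 3 the Ricci curvature is enough.

\begin{theorem}(Schoen-Yau \cite{SY3})\label{tSY}
A complete noncompact 3-manifold with positive Ricci curvature is diffeomorphic to $\R^3$.
\end{theorem}

The case $Ric\geq0$ was settled by Liu \cite{Liu}. Theorem \ref{tSY} fails in dimension 4, where $S^2\times\R^2$ carries a complete metric with $Ric>0$. The expected substitute for the Ricci condition involves the isotropic curvature of Micallef-Moore \cite{MM}. For an orthonormal four-frame and $\lambda\in[-1,1]$, put
$$
I_\lambda=R_{1313}+R_{2323}+\lambda^2(R_{1414}+R_{2424})-2\lambda R_{1234}.
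$$
A metric has positive isotropic curvature (PIC) if $I_1>0$ for all frames. It is PIC1 if $I_\lambda>0$ for all frames and all $\lambda$, and weakly PIC1 if $I_\lambda\geq0$. Taking $\lambda=1$ and $\lambda=0$ shows that PIC1 implies PIC and $Ric>0$.

It is conjectured that a complete noncompact PIC1 manifold is diffeomorphic to $\R^n$; see \cite{HL} and \cite{To} for this circle of problems. The closest result we know of assumes maximal volume growth. We write $|B_r|$ for the volume of the ball of radius $r$ about a fixed point.

\begin{theorem}(He-Lee \cite{HL})\label{tHL}
A complete weakly PIC1 manifold $M^n$ with $|B_r|\geq cr^n$ for some $c>0$ and all $r>0$ is diffeomorphic to $\R^n$.
\end{theorem}

Other results also need a hypothesis at infinity. Shen \cite{Sh} controls the homotopy type when the Busemann function is proper, a property that can fail under $Ric>0$ \cite{PW}. Huang \cite{Hu} classifies complete 4-manifolds with uniformly PIC and bounded geometry. The closed case is understood in every dimension \cite{CTZ}, \cite{BT}. To our knowledge, it has remained open even whether $S^2\times\R^2$ admits a complete PIC1 metric.

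Our first theorem describes the homotopy type in dimension 4, with no hypothesis at infinity.

\begin{theorem}\label{tA}
Let $(M^4,g)$ be complete, connected and noncompact. Suppose that
\begin{equation}\label{hyp}
\begin{split}
&(i)\ \ Ric\geq0,\\
&(ii)\ \text{the isotropic curvature is nonnegative},
\end{split}
\end{equation}
and that $g$ is PIC at some point. Then one of the following holds:\\
(a) the universal cover $\tilde M$ is isometric to $\R\times(S^3,g')$ for some metric $g'$;\\
(b) $\tilde M$ is contractible and $\pi_1(M)$ is isomorphic to a subgroup of $\Q$.\\
In case (b), if $\tilde M$ is the interior of a compact smooth manifold, then it is homeomorphic to $\R^4$.
\end{theorem}

Case (a) is impossible when $Ric>0$, so we obtain:

\begin{corollary}\label{cA}
A complete noncompact PIC1 4-manifold is aspherical. If its fundamental group is finite, it is contractible. If in addition it is the interior of a compact smooth manifold, it is homeomorphic to $\R^4$.
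\end{corollary}

Our second theorem identifies the smooth structure.

\begin{theorem}\label{tB}
Let $(M^4,g)$ be complete and connected. Suppose that (\ref{hyp}) holds and that
\begin{equation}\label{growth}
\lim_{r\to\infty}\frac{|B_r|}{r^3}=\infty.
\end{equation}
Then $M$ is diffeomorphic to $\R^4$.
\end{theorem}

A weakly PIC1 metric satisfies (\ref{hyp}), and maximal volume growth implies (\ref{growth}). So Theorem \ref{tB} contains the case $n=4$ of Theorem \ref{tHL}, with both hypotheses weakened. The example $S^1\times\R^3$ shows that (\ref{growth}) cannot be replaced by $|B_r|\geq cr^3$ for large $r$.

\begin{remark}
We do not prove the full PIC1 conjecture in dimension 4. It follows from Theorem \ref{tB} under (\ref{growth}). When (\ref{growth}) fails, two possibilities remain: a fundamental group that is a nonzero subgroup of $\Q$, and a contractible manifold other than the standard $\R^4$. The group $\Z$ does occur under the hypotheses of Theorem \ref{tA}.
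\end{remark}

The theorems are proved in Section 3. He and Lee run the Ricci flow on $M$ and use the volume growth to prevent collapsing. We start instead from an idea of Chen and Zhu \cite{CZ}. In dimension 4 the least isotropic curvature is a generalized scalar curvature. An integral inequality therefore produces a conformal PIC metric, to which the classification of \cite{CTZ} applies.

We apply this idea to closed hypersurfaces of $M\times\R$. The first step shows that stability for a weighted area gives exactly the integral inequality that is needed. The second step builds weights from Green's functions, so that stable hypersurfaces exist and enclose any given compact set. Under (\ref{growth}) the hypersurface can be taken to be the double of a large domain of $M$.

\begin{remark}
Generalized scalar curvatures of this kind go back to Gursky-LeBrun \cite{GL}. Combining stability with a conformal change is the method of Schoen-Yau \cite{SY1} for scalar curvature; Shen-Ye \cite{ShY} used it for Ricci curvature. Our hypersurfaces are $\mu$-bubbles in the sense of Gromov \cite{Gr}, weighted as in Chodosh-Li \cite{CL}. The long tubes in Lemma \ref{ldouble} are modelled on the blow-up of Jang's equation in \cite{SY2}. The topological argument for the last assertion of Theorem \ref{tA} follows Chodosh-M\'aximo-Mukherjee \cite{CMM}.
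\end{remark}

We also mention that isotropic curvature by itself is rather flexible at large scales. Chow and Wang \cite{CW} recently constructed uniformly PIC spheres of arbitrarily large Urysohn 1-width.

\section{Generalized Scalar Curvature of Stable Hypersurfaces}

On a Riemannian 4-manifold let $\iota_g(x)$ be the minimum of $I_1$ over the orthonormal frames at $x$. This continuous function is one third of the generalized scalar curvature of \cite{CZ}:
$$
3\iota_g=R_g-6\max\{\lambda_{\max}(W_+),\lambda_{\max}(W_-)\}.
$$
Consequently
\begin{equation}\label{conf}
\iota_{u^2g}=u^{-3}(-2\Delta u+\iota_gu).
\end{equation}

\begin{lemma}\label{lconf}(See \cite{CZ}, \cite{GL})
Let $(\Sigma^4,g)$ be closed, and suppose that $\int_\Sigma2|\nabla\psi|^2+\iota_g\psi^2>0$ for all nonzero $\psi\in W^{1,2}$. Then $g$ is conformal to a smooth PIC metric. This metric can be chosen invariant under a given isometric involution.
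\end{lemma}

\begin{proof}
The first eigenvalue $\lambda_1$ of $-2\Delta+\iota_g$ is positive. Choose a smooth invariant function $\iota'$ with $\iota_g-\lambda_1/2\leq\iota'\leq\iota_g$. On each component let $u$ be the normalized positive first eigenfunction of $-2\Delta+\iota'$. Then $\iota_{u^2g}>0$ by (\ref{conf}).
\end{proof}

\begin{theorem}(Chen-Tang-Zhu \cite{CTZ})\label{tCTZ}
A closed connected PIC 4-manifold is diffeomorphic to a connected sum of copies of $S^4$, $\R P^4$ and quotients of the round cylinder $\R\times S^3$ by discrete cocompact groups of isometries acting freely.
\end{theorem}

Such a manifold is finitely covered by $\#^kS^1\times S^3$ for some $k\geq0$. Hence its second Betti number and its second homotopy group vanish, its fundamental group is virtually free, and its universal cover is diffeomorphic to an open subset of $S^4$.

From now on $M^4$ is complete, connected and noncompact, and satisfies (\ref{hyp}). Let $N$ be the Riemannian product $M\times\R$ or $M\times S^1$. We write $y$ for the last coordinate and $\pi:N\to M$ for the projection, and regard functions on $M$ as functions on $N$. A hypersurface $\Sigma\subset N$ has unit normal $\nu$, second fundamental form $A$ and mean curvature $H=\mathrm{div}_\Sigma\nu$. We put $\nu_y=\langle\nu,\partial_y\rangle$.

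\begin{lemma}\label{lgauss}
Every hypersurface $\Sigma\subset N$ satisfies
$$
\iota_\Sigma+Ric_N(\nu,\nu)+|A|^2\geq\tfrac12\iota_M+\tfrac12H^2.
$$
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_4$ be an orthonormal frame of $\Sigma$, and set $z=e_1+ie_2$ and $w=e_3+ie_4$. The isotropic curvature of the frame is $R^\Sigma(z,w,\bar z,\bar w)$. By the Gauss equation it equals $R^N(z,w,\bar z,\bar w)+\det\mathcal A$, where
$$
\mathcal A=\begin{pmatrix}A(z,\bar z)&A(z,\bar w)\\A(w,\bar z)&A(w,\bar w)\end{pmatrix}.
$$
This Hermitian matrix has trace $H$, and
$$
|\mathcal A|^2=(A_{11}+A_{22})^2+(A_{33}+A_{44})^2+2(A_{13}+A_{24})^2+2(A_{23}-A_{14})^2\leq2|A|^2.
$$
Therefore
\begin{equation}\label{det}
\det\mathcal A=\tfrac12(H^2-|\mathcal A|^2)\geq\tfrac12H^2-|A|^2.
\end{equation}

A unitary change of the pair $(z,w)$ gives another orthonormal frame with the same value of $R^N(z,w,\bar z,\bar w)$. So we may assume that $dy(z)=0$ and that $dy(w)$ is purely imaginary. Then $e_1,e_2,e_3$ are tangent to $M$. Complete them to an orthonormal frame $e_1,e_2,e_3,e$ of $M$. We have
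$$
e_4=\lambda e+\mu\partial_y,\qquad \nu=\pm(\mu e-\lambda\partial_y),\qquad\lambda^2+\mu^2=1.
$$
In the frame $e_1,e_2,e_3,e$, expanding both sides verifies that
\begin{equation*}
\begin{split}
R^N(z,w,\bar z,\bar w)+Ric_N(\nu,\nu)&=I_\lambda+(1-\lambda^2)Ric_{44}\\
&=\frac{(1+\lambda)^2}{4}I_1+\frac{(1-\lambda)^2}{4}I_{-1}+\frac{1-\lambda^2}{2}(Ric_{33}+Ric_{44}).
\end{split}
\end{equation*}
Both $I_1$ and $I_{-1}$ are isotropic curvatures of $M$. By (\ref{hyp}) the right side is at least $\frac12\iota_M$. Adding (\ref{det}) proves the lemma.
\end{proof}

Let $V>0$ and $h$ be smooth functions on a Riemannian manifold. For bounded sets $E$ of finite perimeter, with reduced boundary $\partial^*E$, define
\begin{equation}\label{func}
\F(E)=\int_{\partial^*E}V^2-\int_EhV^2.
\end{equation}
Put $v=\log V$. The boundary $\Sigma$ of a smooth critical point, with outward normal $\nu$, satisfies $H+2v_\nu=h$. The linearization of $H+2v_\nu-h$ under the normal variation $\phi\nu$ is
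\begin{equation}\label{jac}
J\phi=-V^{-2}\mathrm{div}_\Sigma(V^2\nabla\phi)-\big(|A|^2+Ric(\nu,\nu)-2\nabla^2v(\nu,\nu)+h_\nu\big)\phi.
\end{equation}
The critical point is called stable if $\int_\Sigma V^2\phi J\phi\geq0$ for all $\phi$.

\begin{lemma}\label{ldescent}
Suppose that $V$ and $h$ are functions on $N$ with
\begin{equation}\label{dec}
\tfrac12\iota_M-2\frac{\Delta V}{V}-|\nabla h|>0.
\end{equation}
Then the boundary $\Sigma$ of any smooth stable critical point of $\F$ satisfies the hypothesis of Lemma \ref{lconf}.
\end{lemma}

\begin{proof}
In this proof $\nabla v$ and $\nabla\psi$ are gradients along $\Sigma$. We have
$$
\nabla^2v(\nu,\nu)=\frac{\Delta_NV}{V}-|\nabla v|^2-v_\nu^2-Hv_\nu-\Delta_\Sigma v.
$$
Put $\phi=\psi/V$ in the stability inequality and integrate the term $\psi^2\Delta_\Sigma v$ by parts. This gives
\begin{equation*}
\begin{split}
&\int_\Sigma|\nabla\psi|^2+2\psi\langle\nabla\psi,\nabla v\rangle-\psi^2|\nabla v|^2\\
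&\qquad\geq\int_\Sigma\Big(|A|^2+Ric_N(\nu,\nu)-2\frac{\Delta_NV}{V}+2v_\nu^2+2Hv_\nu+h_\nu\Big)\psi^2.
\end{split}
\end{equation*}
The integrand on the left equals $2|\nabla\psi|^2-|\nabla\psi-\psi\nabla v|^2$. Add $\int\iota_\Sigma\psi^2$ to both sides and apply Lemma \ref{lgauss}. Since $\frac12H^2+2Hv_\nu+2v_\nu^2=\frac12h^2$, we obtain
$$
\int_\Sigma2|\nabla\psi|^2+\iota_\Sigma\psi^2\geq\int_\Sigma\Big(\tfrac12\iota_M-2\frac{\Delta_NV}{V}+\tfrac12h^2+h_\nu\Big)\psi^2.
$$
The last bracket is positive by (\ref{dec}).
\end{proof}

We next look for minimizers that enclose a given compact set. Call a smooth function $G:X\to(0,1)$ on a manifold $X$ \emph{thin} if, for every compact $C\subset X$,
$$
\inf\Big\{\int_X|\nabla\zeta|\,G^2:\ \zeta\text{ is Lipschitz with compact support},\ \zeta=1\text{ on }C\Big\}=0.
$$
The following lemma uses standard arguments, which we give in the Appendix.

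\begin{lemma}\label{lexist}
Let $X$ be a complete connected manifold of dimension $4$ or $5$ with $Ric\geq0$ and $|B_r|/r\to\infty$. Let $G$ be thin, let $V_0$ be smooth with $1\leq V_0\leq2$, and let $0\leq h\in C_c^\infty(X)$. Put $V=G+\eps V_0$ with $0<\eps\leq1$. Then:\\
(a) $\F$ attains its infimum. Each minimizer is represented by an open set with smooth boundary, and there is a minimizer of least volume.\\
(b) If $K\subset\{h>0\}$ is compact and $\eps$ is small enough, every minimizer contains $K$.
\end{lemma}

Suppose now that
\begin{equation}\label{sub}
\iota_M\not\equiv0\qquad\text{or}\qquad M\text{ is nonparabolic}.
\end{equation}
Choose $q\in C_c^\infty(M)$ with $0\leq q\leq\iota_M/4$, and with $q\not\equiv0$ if $\iota_M\not\equiv0$. Write $L=-\Delta+q$, on $M$ as well as on $N$.

The operator $L$ has a positive minimal Green's function on $M$. If $q\equiv0$, this is the definition of nonparabolicity. Otherwise it holds because the constant $1$ is a positive supersolution that is not a solution (see \cite{Pi}).

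\begin{lemma}\label{lweight}
Assume (\ref{sub}).\\
(a) There is a smooth function $V_0$ on $M$ with $1\leq V_0\leq2$ and $LV_0>0$.\\
(b) For every compact $C\subset M\times\R$ there is a thin function $G$ on $M\times\R$, even in $y$, with $LG\geq0$ everywhere and $LG>0$ on $C$.\\
(c) If (\ref{growth}) holds, then for every compact $C\subset M$ there is a thin function $G$ on $M$ with $LG\geq0$ everywhere and $LG>0$ on $C$.
\end{lemma}

\begin{proof}
Let $L_M$ be the self-adjoint realization of $L$ on $L^2(M)$. For $0\leq\rho\in C_c^\infty(M)$ with $\rho\not\equiv0$, the potential $u_\rho=\int_0^\infty e^{-tL_M}\rho\,dt$ is smooth and positive, and $Lu_\rho=\rho$.

Let $\Theta(s)=s/(1+s)$. Since $\Theta''\leq0$ and $\Theta(s)\geq s\Theta'(s)$, every positive function $u$ satisfies
$$
L\Theta(u)\geq\Theta'(u)Lu,\qquad 0<\Theta(u)<\min\{1,u\}.
$$

(a) Choose $\rho_j$ so that the sets $\{\rho_j>0\}$ cover $M$. Take $V_0=1+\sum_jc_j\Theta(u_{\rho_j})$, where $c_j>0$, $\sum c_j\leq1$, and the series converges in $C^\infty_{loc}$.

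(b) Choose $\rho$ as above and an even function $0\leq\eta\in C_c^\infty(\R)$ with $\rho(x)\eta(y)>0$ on $C$. Define
$$
u(x,y)=\int_0^\infty(e^{-tL_M}\rho)(x)\,(e^{t\partial_y^2}\eta)(y)\,dt.
$$
Then $0<u\leq u_\rho\sup\eta$ and $Lu=\rho\eta$. We take $G=\Theta(u)$, and it remains to prove that $G$ is thin.

Let $m$ be the spectral measure of $\rho$ for $L_M$. We have
$$
\int s^{-1}\,dm(s)=\int_M\rho u_\rho<\infty,
$$
so $m$ has no atom at $0$. Minkowski's inequality and the identity
$$
\int_0^\infty(4\pi t)^{-1/2}e^{-y^2/4t-st}\,dt=\frac{e^{-|y|\sqrt s}}{2\sqrt s}
$$
give
$$
\|u(\cdot,y)\|_{L^2(M)}\leq\frac12\int_\R\eta(y')\Big(\int s^{-1}e^{-2|y-y'|\sqrt s}\,dm(s)\Big)^{1/2}dy'.
$$
The right side is bounded, and it tends to $0$ as $|y|\to\infty$ by dominated convergence.

Let $\zeta$ be a product of linear cutoffs, equal to $1$ on $B_r\times[-T,T]$ and to $0$ outside $B_{r+1}\times[-T-1,T+1]$. Then
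$$
\int|\nabla\zeta|G^2\leq\int_{M\times\{T\leq|y|\leq T+1\}}u^2+\int_{(M\setminus B_r)\times[-T-1,T+1]}u^2.
$$
The right side tends to $0$ if we let first $r\to\infty$ and then $T\to\infty$.

(c) Take $G=\Theta(u_\rho)$ with $\rho>0$ on $C$. Since $q\geq0$, the Green's function estimate of Li-Yau \cite{LY} gives
$$
u_\rho\leq c\int_r^\infty\frac{t\,dt}{|B_t|}\qquad\text{outside }B_r
$$
for all large $r$. By (\ref{growth}) there are arbitrarily large $r$ such that $|B_t|/t^3\geq|B_r|/r^3$ for all $t\geq r$. For these $r$ we have $G\leq cr^2/|B_r|$ outside $B_r$. The linear cutoff between $B_r$ and $B_{2r}$ then satisfies
$$
\int|\nabla\zeta|G^2\leq16c^2\frac{r^3}{|B_r|}\longrightarrow0.
$$
\end{proof}

With $V=G+\eps V_0$ we have $V\leq3$, and so
$$
\tfrac12\iota_M-2\frac{\Delta V}{V}\geq2\frac{LV}{V}>\tfrac23LG.
$$
Thus (\ref{dec}) holds for every $\eps\in(0,1]$ as soon as
\begin{equation}\label{smallh}
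|\nabla h|\leq\tfrac23LG.
\end{equation}

\begin{corollary}\label{cenclose}
Assume (\ref{sub}), and let $K\subset M$ be compact. Then $K\times\{0\}$ lies in a bounded open set $E\subset M\times\R$ with smooth boundary, invariant under $y\mapsto-y$, such that $\partial E$ carries an invariant PIC metric.
\end{corollary}

\begin{proof}
Choose $0\leq h\in C_c^\infty(M\times\R)$, even in $y$ and positive on $K\times\{0\}$. Take $G$ from Lemma \ref{lweight}(b) with $C=\mathrm{supp}\,h$. Multiplying $h$ by a small constant, we may assume (\ref{smallh}).

A complete noncompact manifold with $Ric\geq0$ has infinite volume, so Lemma \ref{lexist} applies to $X=M\times\R$. It gives a minimizer $E$ containing $K\times\{0\}$. The reflection $E'$ of $E$ is also a minimizer. So is $E\cup E'$, by the general inequality
\begin{equation}\label{submod}
\F(E\cup E')+\F(E\cap E')\leq\F(E)+\F(E').
\end{equation}
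Now apply Lemmas \ref{ldescent} and \ref{lconf} to $E\cup E'$.
\end{proof}

\section{Proof of Theorems}

Both theorems begin with the following lemma.

\begin{lemma}\label{lH2}
Assume (\ref{sub}). If $M$ is orientable, then $H_2(M;\R)=0$. If $M$ is simply connected and has one end, then $M$ is contractible.
\end{lemma}

\begin{proof}
Suppose that $H_2(M;\R)\neq0$. By Poincar\'e duality there are closed 2-forms $\alpha,\beta$ with $K=\mathrm{supp}\,\alpha$ compact and $\int_M\alpha\wedge\beta\neq0$. Take $E$ from Corollary \ref{cenclose} and put $\Sigma=\partial E$.

The form $\pi^*\alpha$ vanishes near $\Sigma\cap\{y=0\}$. Its restriction to $\Sigma\cap\{y>0\}$ therefore extends by zero to a closed form $\alpha'$ on $\Sigma$. Stokes' theorem on $E\cap\{y>0\}$ gives
$$
\int_\Sigma\alpha'\wedge\pi^*\beta=\pm\int_M\alpha\wedge\beta\neq0.
$$
Hence $b_2(\Sigma)\neq0$, contrary to Theorem \ref{tCTZ}.

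Now let $M$ be simply connected with one end. Then $H_3(M;\Lambda)\cong H_c^1(M;\Lambda)=0$ for $\Lambda=\Z$ and $\Lambda=\Z/p$. By the universal coefficient theorem $H_2(M;\Z)$ is torsion free, so it vanishes. Also $H_4(M;\Z)=0$, since $M$ is noncompact. The theorems of Hurewicz and Whitehead show that $M$ is contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tA}]
Every cover of $M$ is noncompact and satisfies (\ref{hyp}) and (\ref{sub}). If $\tilde M$ has more than one end, the Cheeger-Gromoll theorem splits it as $\R\times Y$ with $Y$ closed and simply connected. By Perelman's theorem we are in case (a).

Otherwise $\tilde M$ is contractible by Lemma \ref{lH2}, and so $\pi_1(M)$ is torsion free. If $\pi_1(M)$ contained $\Z^2$, some orientable cover of $M$ would be homotopy equivalent to $T^2$, contrary to Lemma \ref{lH2}.

Since $Ric\geq0$, the theorems of Milnor and Gromov show that finitely generated subgroups of $\pi_1(M)$ are virtually nilpotent. A torsion free, finitely generated, virtually nilpotent group that does not contain $\Z^2$ is cyclic. Thus $\pi_1(M)$ is torsion free and locally cyclic, and hence embeds in $\Q$. This is case (b).

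Finally, suppose that $\tilde M$ is the interior of a compact contractible smooth manifold $W$. Then $\partial W$ is a homology sphere. Apply Corollary \ref{cenclose} to $\tilde M$, with $K$ the complement of an open collar of $\partial W$.

By symmetry, $\Sigma=\partial E$ meets $\{y=0\}$ orthogonally. In the invariant PIC metric, $\Sigma_+=\Sigma\cap\{y\geq0\}$ has totally geodesic boundary, and a small conformal change makes this boundary strictly convex. Fraser \cite{Fr} proved that a compact domain $D$ with two-convex boundary in a PIC $n$-manifold has $\pi_i(D,\partial D)=0$ for $2\leq i\leq n/2$. Moreover, $\Sigma_+$ is a retract of $\Sigma$. So the fundamental group of each component of $\partial\Sigma_+$ injects into that of a component of $\Sigma$, and is virtually free.

The hypersurface $\partial\Sigma_+$ lies in the collar and bounds a compact domain containing $K$. Hence one of its components maps to $\partial W$ with nonzero degree. A virtually free group has no rational homology in degree 3, so $\partial W$ has no aspherical prime factor. By Perelman's theorem, $\partial W$ is $S^3$ or a connected sum of Poincar\'e spheres with either orientation.

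No nonempty sum of this kind bounds a smooth contractible manifold. This consequence of the work of Taubes \cite{Ta} is explained in \cite{CMM}. So $\partial W=S^3$, and $\tilde M$ is homeomorphic to $\R^4$ by Freedman's theorem.
\end{proof}

The hypersurface in Corollary \ref{cenclose} need not be a union of two graphs. Under (\ref{growth}) the weight can be taken independent of $y$, which removes this difficulty. Note that (\ref{growth}) makes $M$ nonparabolic \cite{LY}, so (\ref{sub}) holds.

\begin{lemma}\label{ldouble}
Assume (\ref{growth}), and let $K\subset M$ be compact and connected. Then $K$ lies in a bounded connected open set $\Omega_0$ with smooth boundary such that:\\
(a) $M\setminus\overline{\Omega}_0$ has no bounded component;\\
(b) each component of $\partial\Omega_0$ has finite fundamental group;\\
(c) $\Omega_0$ embeds smoothly in a closed PIC manifold that is homeomorphic to the double of $\overline{\Omega}_0$.
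\end{lemma}

\begin{proof}
Step 1. Choose $0\leq h\in C_c^\infty(M)$ positive on $K$, and take $G$ from Lemma \ref{lweight}(c) with $C=\mathrm{supp}\,h$. After scaling $h$ we may assume that
$$
|\nabla h|+2h\leq\tfrac23LG.
$$
Let $\F_0$ be the functional (\ref{func}) on $M$, with $V=G+\eps V_0$ and $\eps$ small. By Lemma \ref{lexist} it has a minimizer $\Omega$ of least volume, and $K\subset\Omega$. Let $\Omega_0$ be the component of $\Omega$ containing $K$.

Filling in a bounded component of $M\setminus\overline\Omega_0$ would decrease $\F_0$, because $h\geq0$. This proves (a).

The set $\Omega\times S^1$ is a stable critical point in $M\times S^1$ for the same functions $V$ and $h$. By Lemmas \ref{ldescent} and \ref{lconf}, $\Gamma\times S^1$ admits a PIC metric for each component $\Gamma$ of $\partial\Omega$. So $\pi_1(\Gamma)\times\Z$ is virtually free. This forces $\pi_1(\Gamma)$ to be finite, which proves (b).

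\medskip
Step 2. For $T>4$ choose a smooth even function $\beta_T(y)$, nonincreasing in $|y|$, with $|\beta_T'|\leq2$, $\beta_T=1$ on $[-T,T]$, and $\beta_T=0$ for $|y|\geq T+1$. Let $\F_T$ be the functional (\ref{func}) on $M\times\R$ defined by $V(x)$ and $h(x)\beta_T(y)$. These data satisfy (\ref{smallh}).

The proof of Lemma \ref{lexist}(a) uses only that $V$ lies between two positive constants, so $\F_T$ has a minimizer $E$. We claim that $E\cap(\Omega\times\R)$ is also a minimizer.

Put $D=\Omega\times(-S,S)$, where $\overline E\subset M\times(-S,S)$. For any bounded set $U\supset\Omega$ of finite perimeter in $M$, the minimality of $\Omega$ gives
$$
\int_{\partial^*U}V^2-\int_{\partial\Omega}V^2\geq\int_{U\setminus\Omega}hV^2\geq\beta_T(y)\int_{U\setminus\Omega}hV^2.
$$
Apply this to the horizontal slices of $E\cup D$ and integrate in $y$. The sets $E\cup D$ and $D$ have the same top and bottom faces, so $\F_T(E\cup D)\geq\F_T(D)$. The claim now follows from (\ref{submod}).

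Next apply Steiner symmetrization in $y$. It does not increase the weighted perimeter, since $V$ is independent of $y$. It does not decrease $\int_Eh\beta_TV^2$. We obtain a smooth symmetric minimizer $E_T\subset\Omega\times\R$ whose slices $E_T(y)\subset M$ decrease as $|y|$ increases. By Lemmas \ref{ldescent} and \ref{lconf}, $\Sigma_T=\partial E_T$ admits a PIC metric.

\medskip
Step 3. We show that $\Sigma_T$ is the double of the closure of $E_T(0)$. On $\Sigma_T\cap\{y>0\}$ we have $\nu_y\geq0$. Vertical translations preserve the metric and $V$, so (\ref{jac}) gives
$$
J\nu_y=-h\beta_T'\geq0\qquad\text{on }\Sigma_T\cap\{y>0\}.
$$
Each component of this set has a highest point, and there $\nu_y=1$. By the strong maximum principle, $\nu_y>0$ throughout $\Sigma_T\cap\{y>0\}$.

Thus an upward vertical line leaves $E_T$ at each point where it meets $\Sigma_T\cap\{y>0\}$, and so there is at most one such point. By symmetry, $\Sigma_T$ meets $\{y=0\}$ orthogonally. It follows that $\pi$ maps $\Sigma_T\cap\{y>0\}$ diffeomorphically onto $E_T(0)$, and maps $\Sigma_T\cap\{y\geq0\}$ homeomorphically onto its closure.

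\medskip
Step 4. Comparing $E_T$ with $\Omega\times(-T,T)$ gives
$$
\int_{-T}^T\F_0(E_T(y))\,dy-2\int_MhV^2\leq\F_T(E_T)\leq2T\F_0(\Omega)+2\int_\Omega V^2.
$$
Since $\F_0(E_T(y))\geq\F_0(\Omega)$, there are heights $y_T\in[T/2,T]$ with $\F_0(E_T(y_T))\to\F_0(\Omega)$ as $T\to\infty$.

The sets $E_T(y_T)$ lie in $\Omega$ and have bounded perimeter. Any subsequential $L^1$ limit is a minimizer of $\F_0$ contained in $\Omega$, so it equals $\Omega$ by the choice of least volume. As the slices are monotone, $E_T\to\Omega\times\R$ in $L^1_{loc}$.

In $M\times(-2,2)$ all the sets $E_T$ locally minimize the same functional. By the regularity theory (see \cite{Mg}), their boundaries converge in $C^1$ to $\partial\Omega\times\R$ on $\{|y|\leq1\}$. Hence the closure of $E_T(0)$ is diffeomorphic to $\overline\Omega$ for large $T$. The component of $\Sigma_T$ corresponding to $\Omega_0$ gives (c).
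\end{proof}

\begin{proof}[Proof of Theorem \ref{tB}]
Step 1. We show that $M$ is contractible. The cover $\tilde M$ also satisfies (\ref{growth}). It is therefore nonparabolic, and it has one end by the splitting theorem. By Lemma \ref{lH2} it is contractible, so $\pi_1(M)$ is torsion free.

Suppose that $\gamma\in\pi_1(M)$ has infinite order. Following Anderson \cite{An}, lift $B_r$ to a Dirichlet domain and translate it by $\gamma^k$ for $0\leq k\leq r$. These translates are essentially disjoint and lie in a ball of radius $cr$. By Bishop's inequality $r|B_r|\leq c'r^4$, contrary to (\ref{growth}). So $M=\tilde M$.

\medskip
Step 2. Every compact connected smooth domain $K_0\subset M$ embeds smoothly in $S^4$. Indeed, choose a compact connected set $K\supset K_0$ in which all loops of $K_0$ are contractible. Lemma \ref{ldouble}(c) embeds a neighborhood of $K$ in a closed PIC manifold. The restriction of this embedding to $K_0$ lifts to the universal cover, which is an open subset of $S^4$.

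\medskip
Step 3. Let $K$ be compact and connected, and let $\Omega_0\supset K$ be given by Lemma \ref{ldouble}. Since $M$ is simply connected with one end, part (a) shows that $\Gamma=\partial\Omega_0$ is connected. By part (b) and Perelman's theorem, $\Gamma=S^3/F$ is a spherical space form. We claim that $F$ is trivial.

Let $Z$ be the double of $\overline\Omega_0$. It is orientable and homeomorphic to a PIC manifold. Since $\overline\Omega_0$ is a retract of $Z$, the maps from $F$ to $\pi_1(\overline\Omega_0)$ and to $\pi_1(Z)$ have the same kernel $F_0$.

We first show that $F_0$ is trivial. Let $U$ be the universal cover of $\overline\Omega_0$. Its double covers $Z$, and so has $\pi_2=0$. A loop in $\partial U$ bounds a disk in $U$, and doubling the disk gives a 2-sphere. The Mayer-Vietoris boundary of the class of this sphere is the class of the loop. Hence $H_1(\partial U;\Z)=0$, which means that $F_0$ is perfect.

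If $F_0\neq1$, then $F$ is not solvable. By the classification of spherical space forms, $F$ is then the product of the binary icosahedral group and a cyclic group $\Z/k$, and $H_1(\Gamma)=\Z/k$. By Step 2, $\Gamma$ embeds smoothly in $S^4$, so $H_1(\Gamma)$ is the direct sum of two isomorphic groups \cite{Ha}. Thus $k=1$ and $\Gamma$ is the Poincar\'e sphere. By Rokhlin's theorem this manifold has no smooth embedding in $S^4$. So $F_0=1$, and $F$ injects into $\pi_1(Z)$.

Next we use Theorem \ref{tCTZ}. An orientation preserving isometry of $\R\times S^3$ that reverses $\R$ has a fixed point. Each nontrivial summand of $Z$ therefore fibers over a circle, with fiber $S^3/F_i$ and orientation preserving monodromy. So $\pi_1(Z)$ is a free product of groups $F_i\rtimes\Z$. If $F\neq1$, then after conjugation $F\subset F_i$ for some $i$.

The group $H_3(F_i;\Z)$ is cyclic of order $|F_i|$, generated by the class of $S^3/F_i$, and likewise for $F$. Consider the maps
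$$
H_3(F;\Z)\to H_3(F_i;\Z)\to H_3(F_i\rtimes\Z;\Z)\to H_3(\pi_1(Z);\Z).
$$
The first sends a generator to $[F_i:F]$ times a generator, so it is injective. The second is injective by the Wang sequence, because the monodromy fixes the generator. The third is the inclusion of a direct summand.

But the class of $\Gamma$ generates $H_3(F;\Z)$, and its image is zero because $\Gamma$ bounds in $Z$. This contradiction proves the claim.

\medskip
Step 4. By Steps 2 and 3, $\Omega_0$ is diffeomorphic to one side of a smoothly embedded $S^3$ in $S^4$. By Mazur's theorem \cite{Ma}, such an open set is diffeomorphic to $\R^4$. So every compact subset of $M$ lies in an open subset diffeomorphic to $\R^4$. By the Brown-Stallings theorem (see \cite{Mi}), $M$ is diffeomorphic to $\R^4$.
\end{proof}

We close with some examples that test the hypotheses.

\medskip
i) The products $S^2\times\R^2$ and $T^2\times\R^2$ satisfy (\ref{hyp}). They are parabolic and have $\iota\equiv0$. So (\ref{sub}) is needed in Lemma \ref{lH2}, and positivity at one point is needed in Theorem \ref{tA}.

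\medskip
ii) Let $Y$ be $\R^3$ with a rotationally symmetric, asymptotically conical metric of positive curvature. Then $S^1\times Y$ is PIC, has $Ric\geq0$, and has cubic volume growth. So $\pi_1=\Z$ occurs in Theorem \ref{tA}, and the exponent in Theorem \ref{tB} is optimal even for PIC metrics.

\medskip
iii) The product of the hyperbolic plane and the unit 2-sphere is conformally flat and scalar flat. It has $\iota\equiv0$ and exponential volume growth. So the Ricci hypothesis cannot be dropped from Theorem \ref{tB}.

\medskip
iv) The Eguchi-Hanson metric on $T^*S^2$ is Ricci flat and half conformally flat, with maximal volume growth. So it is not enough to assume $I_1\geq0$ for the frames of one orientation.

\begin{remark}
Once $M$ is known to be contractible, the proof of Theorem \ref{tB} uses (\ref{growth}) only to obtain a thin weight independent of $y$. It is natural to ask whether $\tilde M$ is diffeomorphic to $\R^4$ in every instance of Theorem \ref{tA}(b), and whether a non-cyclic subgroup of $\Q$ can occur there.
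\end{remark}

\section{Appendix}

We use the standard theory of sets of finite perimeter \cite{Mg}. Write $P$ for the unweighted perimeter, $n=\dim X$, and $o$ for a base point.

Since $Ric\geq0$, the Sobolev-Poincar\'e inequality \cite{MS} gives, for every ball $B$ of radius $r$ and every set $U$ of finite perimeter,
\begin{equation}\label{iso}
\min\{|B\cap U|,|B\setminus U|\}^{\frac{n-1}{n}}\leq C_n\,r\,|B|^{-\frac1n}P(U;B).
\end{equation}
As $X$ is noncompact, $B(x,3r)\setminus B(x,r)$ contains a ball of radius $r$. By volume comparison, that ball has volume at least $3^{-n}|B(x,r)|$. Applying (\ref{iso}) on $B(x,3r)$, we get
\begin{equation}\label{iso2}
|U|^{\frac{n-1}{n}}\leq C_n'\,r\,|B(x,r)|^{-\frac1n}P(U)\qquad\text{for }U\subset B(x,r).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lexist}]
(a) Here $\eps$ is fixed, and the constants depend only on $n$, $h$ and the positive upper and lower bounds for $V$. Let $E_j$ minimize $\F$ among subsets of $B(o,j)$. Since $\F(E_j)\leq\F(\emptyset)=0$, we have $P(E_j)\leq C$.

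Let $x$ be a point such that $a(s)=|E_j\cap B(x,s)|$ is positive for all $s>0$. Put $r=d(o,x)/2$, and suppose that $\mathrm{supp}\,h\subset B(o,r)$. Comparison with $E_j\setminus B(x,s)$ gives
$$
P(E_j\cap B(x,s))\leq Ca'(s)\qquad\text{for almost every }s<r.
$$
By (\ref{iso2}), $(a^{1/n})'\geq c\,r^{-1}|B(x,r)|^{1/n}$. Integrating and using volume comparison, we obtain
$$
|E_j\cap B(o,3r)|\geq a(r)\geq c_0|B(o,3r)|
$$
for a constant $c_0\in(0,\frac12]$.

Since $E_j$ is bounded and $X$ has infinite volume, there is $t\geq3r$ with $|E_j\cap B(o,t)|=c_0|B(o,t)|$. Now (\ref{iso}) gives
$$
|B(o,t)|/t\leq CP(E_j)\leq C'.
$$
The growth hypothesis then bounds $t$, and hence $r$, independently of $j$.

So all the $E_j$ lie in one ball, up to null sets. For large $j$ the value $\F(E_j)$ is therefore constant, and $E_j$ minimizes among all bounded sets. The same bounds apply to every minimizer, so compactness gives one of least volume.

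The weighted perimeter is the perimeter of a smooth conformal metric. As $n\leq7$, minimizers have smooth boundary.

(b) Let $E_\eps$ be any minimizer. Let $\zeta$ be Lipschitz with compact support and equal to $1$ on $\mathrm{supp}\,h$. Compare $E_\eps$ with the sets $\{\zeta>t\}$ for $0<t<1$. The coarea formula gives
$$
\int_{X\setminus E_\eps}hG^2\leq\int_X|\nabla\zeta|\,(G+\eps V_0)^2.
$$
Since $G$ is thin, it follows that
\begin{equation}\label{small}
\int_{X\setminus E_\eps}hG^2\to0\qquad\text{as }\eps\to0.
\end{equation}

Fix $r>0$ such that $h>0$ on the closed $r$-neighborhood of $K$. On this neighborhood $V$ lies between positive constants independent of $\eps$. Suppose that $x\in K\setminus E_\eps$, and put $a(s)=|B(x,s)\setminus E_\eps|$, which is positive for $s>0$. Since $h\geq0$, comparison with $E_\eps\cup B(x,s)$ gives
$$
P(B(x,s)\setminus E_\eps)\leq Ca'(s)\qquad\text{for almost every }s<r.
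$$
As in part (a), $a(r)\geq c|B(x,r)|$, now with $c$ independent of $\eps$. This contradicts (\ref{small}) when $\eps$ is small.
\end{proof}

\end{document}
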